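\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\tL}{\widetilde L}
\newcommand{\hC}{\widehat C}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Lines on smooth surfaces]{A smooth surface of degree $d$ contains fewer than $\frac{35}{4}d^2$ lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth surface of degree $d\ge4$ in $\PP^3$, in characteristic $0$ or $p>d$, contains at most $5d(7d^2-28d+30)/(4d-7)<\frac{35}{4}d(d-2)$ lines. This lowers the leading coefficient $11$ in the bounds of Clebsch, Segre and Bauer--Rams, and improves the best known bound for every $d\ge5$. If $d\ge 5$ and only finitely many lines have five-point contact with the surface, we obtain the bound $d(7d-12)$, which is sharp for $d=8$.
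\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\PP^3$ be a smooth surface of degree $d\ge3$ over an algebraically closed field $K$ of characteristic $p$, where $p=0$ or $p>d$. Let $N$ be the number of lines on $X$.

\subsection*{Previous results}
A cubic has $27$ lines. The maximum for quartics is $64$ (Segre \cite{Se}, Rams--Sch\"utt \cite{RS4}). For $d\ge5$ the maximum is unknown. Clebsch \cite{Cl}, following Salmon, obtained $N\le d(11d-24)$, and Voloch \cite{Vo} extended this to $p>d$. Segre \cite{Se} stated the bound $(d-2)(11d-6)$. The best general bound so far is that of Bauer and Rams \cite{BR},
\[
N\le 11d^2-30d+18 .
\]
(It is quoted in \cite{CZ} in the slightly stronger form $11d^2-32d+24$.) For quintics the best bound so far is $N\le127$, due to Rams and Sch\"utt \cite{RS5}.

In the other direction, the Fermat surface has $3d^2$ lines. There are complex surfaces of degrees $6$, $8$, $12$ with $180$, $352$, $864$ lines \cite{BS}. Yu and Zhu \cite{YZ} recently found a quintic with $85$ lines and a surface of degree $10$ with $356$ lines.

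\subsection*{New results}
All the general upper bounds above have the form $11d^2-O(d)$. We improve the leading term.

\begin{theorem}\label{A}
Let $X\subset\PP^3$ be a smooth surface of degree $d\ge4$ in characteristic $0$ or $p>d$. Then
\[
N\ \le\ d(11d-24)-\frac{3d(d-3)(3d-2)}{4d-7}\ =\ \frac{5d\,(7d^2-28d+30)}{4d-7}\ <\ \frac{35}{4}\,d(d-2).
\]
\end{theorem}

The bounds $11d^2-30d+18$ and $11d^2-32d+24$ save $6(d-3)$ and $8(d-3)$ on Clebsch's bound, while Theorem~\ref{A} saves more than $\frac94d(d-3)$. It also gives $125$ for quintics, so it is new for every $d\ge5$.
\[
\begin{array}{l|cccccc}
d&5&6&7&8&12&20\\ \hline
\text{\cite{RS5}, \cite{BR}}&127&234&347&482&1242&3818\\
\text{Theorem \ref{A}}&125&201&295&406&1027&3109
\end{array}
\]

Under an additional hypothesis we get a stronger bound.

\begin{theorem}\label{B}
Let $X$ be as in Theorem~\ref{A}, with $d\ge5$. Suppose that only finitely many lines of $\PP^3$ meet $X$ with multiplicity at least $5$ at some point. Then
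\[
N\le d(7d-12).
\]
The complex Maschke octic satisfies the hypothesis and attains the bound.
\end{theorem}

For $d=3,4,6,8,12$ the values of $d(7d-12)$ are $27,64,180,352,864$, exactly the numbers quoted above. This suggests that $N\le d(7d-12)$ might hold without the hypothesis. We do not prove that.

\subsection*{Method}
The earlier bounds use the flecnodal divisor on $X$. We work instead with the curve $Y$ of \emph{pointed} lines that have four-point contact with $X$, as in \cite[Ch.~11]{EH}. It has a degree $H\cdot Y$ in $\PP^3$ and a degree $\sigma\cdot Y$ in the Grassmannian. The lines on $X$ contribute nothing to the second degree. So the cycle $R$ left after removing them has $\sigma\cdot R\sim6d^3$, whatever $N$ is. We prove
\begin{equation}\label{key}
\Delta\cdot R\ge0,\qquad\text{where }\Delta=(8d-14)H-3\sigma .
\end{equation}
This forces $H\cdot R=d(11d-24)-N$ to be large.

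The class $\Delta$ arises from testing whether the second asymptotic direction also has four-point contact. Along a line, this is the idea behind Segre's bound $8d-14$ for the number of lines meeting a line of the first kind \cite{Se}. Two kinds of components need more work: those along which both directions have four-point contact (Section~\ref{hor}), and those contracted to points of $X$, on which $\Delta$ is negative (Section~\ref{ver}).

\section{The curve of four-point tangents}

Let $X=\{f=0\}$ be as in Theorem~\ref{A}. A line on $X$ has self-intersection $2-d<0$, so $N$ is finite. We may assume $N\ge1$. The integers $1,\dots,d$ are invertible in $K$.

\subsection{Contact schemes}
Let $\Phi$ be the fivefold of pairs $(P,\ell)$, where $\ell\subset\PP^3$ is a line and $P\in\ell$. Let $H$ and $\sigma$ be the pullbacks of the hyperplane class and the Pl\"ucker class. The relative tangent bundle of $\Phi$ over the Grassmannian has class $2H-\sigma$.

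Let $Y_j\subset\Phi$ be the scheme where $f|_\ell$ vanishes to order at least $j$ at $P$. It is the zero scheme of a section of a rank $j$ bundle of relative principal parts. Inside $Y_j$, the scheme $Y_{j+1}$ is cut out by a section $t_j$ of a line bundle of class
\[
M_j=dH+j(\sigma-2H)=(d-2j)H+j\sigma
\]
(see \cite[Ch.~11]{EH}). The projection $\pi:Y_2\to X$ is the $\PP^1$-bundle of tangent directions. Put $S=Y_3$ and $Y=Y_4$.

On $Y_2$ the bundle $\cO(-\sigma)$ is the tautological subbundle of $\pi^*T_X(-2)$. Since $T_X(-2)$ has $c_1=-dH$ and $c_2=(d^2-2d+2)H^2$, the intersection numbers on $Y_2$ are
\[
H^3=0,\qquad H^2\sigma=d,\qquad H\sigma^2=d^2,\qquad \sigma^3=2d(d-1).
\]
Lemma~\ref{curve} below shows that $Y$ is a curve. Its class on $Y_2$ is then $M_2M_3$, and
\begin{equation}\label{degrees}
H\cdot Y=d(11d-24),\qquad \sigma\cdot Y=2d(d-3)(3d-2).
\end{equation}

\subsection{Local formulas}
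Near a point of $X$ choose affine coordinates $x,y,z$ such that $x,y$ are \'etale coordinates on $X$. Put $g=z|_X$, so that $X$ is formally the graph of $g$. Define binary forms
\[
g_j(\xi_1,\xi_2)=(\xi_1\partial_x+\xi_2\partial_y)^jg .
\]
The form $g_2$ is the second fundamental form, a section of $\operatorname{Sym}^2\Omega_X\otimes\cO(d)$. A point is \emph{parabolic} if $g_2$ is degenerate there, and \emph{planar} if $g_2$ is zero there.

On the chart of $Y_2$ where the direction is $(1,s)$, put
\[
G_j=g_j(1,s),\qquad n_j=(\partial_x+s\partial_y)^{j-1}\partial_yg,\qquad \omega=dy-s\,dx .
\]
By Taylor's formula, $t_j$ equals $G_j$ on $Y_j$ up to a unit, for $2\le j\le d$. We have $\partial G_j/\partial s=jn_j$ and
\begin{equation}\label{basic}
dG_j=G_{j+1}\,dx+n_{j+1}\,\omega+jn_j\,ds .
\end{equation}
On $S$ we have $n_2^2=g_{xy}^2-g_{xx}g_{yy}$. Let $S^\circ$ be the part of $S$ over the non-parabolic locus. It is an \'etale double cover of that locus, and $n_2$ is a unit on it.

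Let $L\subset X$ be a line, and choose the coordinates so that $L=\{y=z=0\}$. The tangent planes along $L$ define a morphism $L\to\PP^1$ of degree $d-1$, given locally by $g_y|_L$. It is separable and tamely ramified, and its derivative is $a=g_{xy}|_L$. By Riemann--Hurwitz,
\begin{equation}\label{RH}
\sum_{q\in L}\ord_qa=2d-4,\qquad \ord_qa\le d-2 .
\end{equation}
Since $g_{xx}|_L=0$, a general point of $L$ is not parabolic.

The next lemma is essentially known (cf.\ \cite{BR}, \cite{Vo}). We include a proof because we use its formulas later.

\begin{lemma}\label{curve}
There are finitely many planar points. The surface $S$ is reduced, $S^\circ$ is dense in $S$, and $Y$ has pure dimension one.
\end{lemma}

\begin{proof}
Suppose $B\subset X$ is a complete integral curve of planar points. At $P\in B$, the quadratic form $\sum f_{ij}(P)z_iz_j$ is the product of the nonzero linear form $\sum f_i(P)z_i$ and a second linear form. The coefficients of the second form are sections of $\cO_B(-1)$, so they vanish. Thus all $f_{ij}$ vanish on $B$. By Euler's formula so do all $f_i$, contradicting smoothness.

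Hence every component of the divisor $S\subset Y_2$ dominates $X$. As $X$ contains a line, its general point is not parabolic. So $S^\circ$ is dense and $S$ is reduced.

On $S^\circ$ the forms $dx,\omega$ are a basis of the differentials. Let $\theta$ be the vector field with $dx(\theta)=1$ and $\omega(\theta)=0$. For $j=2$, formula \eqref{basic} gives $\theta s=-G_3/2n_2$. Therefore
\begin{equation}\label{rec}
G_{j+1}\equiv\theta G_j\pmod{G_3}.
\end{equation}
If $G_3$ vanished on a component of $S$, so would every $G_j$ with $j\geq 3$. Then $X$ would be covered by lines, which is impossible.
\end{proof}

\subsection{Components}
Call a component of $Y$ \emph{horizontal} if its image in $X$ is a curve. Each line $L\subset X$ gives a horizontal component $\tL=\{(P,L):P\in L\}$, with $H\cdot\tL=1$ and $\sigma\cdot\tL=0$.

\begin{lemma}\label{contact}
Let $C$ be a component of $Y$ that meets $S^\circ$ and is not of the form $\tL$. Let $m$ be its multiplicity in $Y$, and let $k$ be the order of contact with $X$ of a general $(P,\ell)\in C$. Then $\omega|_C\ne0$ and $k=m+3\le d$.
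\end{lemma}

\begin{proof}
A general line of the family $C$ is not contained in $X$, so $k\le d$. Let $u$ be a uniformizer of $\cO_{S,C}$. If $\theta u\in(u)$, then \eqref{rec} shows that $G_3,\dots,G_d$ all vanish on $C$, a contradiction. So $\theta u$ is a unit. Thus $\theta$ is not tangent to $C$, that is, $\omega|_C\ne0$.

By \eqref{rec}, $\ord_CG_{3+i}\ge m-i$. Since $k\le d$, this gives $m\le d-3$. Hence $1,\dots,m$ are invertible in $K$, and \eqref{rec} gives $\ord_CG_{3+i}=m-i$ for $0\le i\le m$. So $k=m+3$.
\end{proof}

For $P\in X$, let $\mu_P\le d$ be the multiplicity at $P$ of the section of $X$ by its tangent plane at $P$. The fibre $V_P=\pi^{-1}(P)$ lies in $Y$ exactly when $\mu_P\ge4$. It has $H\cdot V_P=0$ and $\sigma\cdot V_P=1$. Define the effective cycle
\[
R=[Y]-\sum_{L\subset X}\tL=\sum_{C\text{ horizontal}}r_C\,C+\sum_{\mu_P\ge4}v_PV_P .
\]

\section{Horizontal components}\label{hor}

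Let $C$ be a horizontal component, $\hC$ its normalization, and $\delta=H\cdot C$. By Lemma~\ref{curve}, the pullback of the form $g_2$ to $\hC$ is nonzero. Let $\eps_q$ be its order at $q\in\hC$, that is, the minimum of the orders of its three coefficients. Put
\[
\eps=\eps(C)=\sum_{q\in\hC}\eps_q,\qquad
\eps^*(C)=\sum_{\mu_P\ge4}\ \sum_{q\mapsto P}\eps_q\ \le\ \eps .
\]
Every $\eps_q$ occurring in $\eps^*(C)$ is at least $2$.

The two roots of $g_2$ give line subbundles $T_1,T_2$ of the pullback of $T_X$ to $\hC$. Equivalently, they give morphisms $\gamma_1,\gamma_2:\hC\to S$. We number them so that $\gamma_1$ is the normalization map of $C$. Put $\sigma_i=\deg\gamma_i^*\sigma\ge0$. Then
\[
\deg T_i=2\delta-\sigma_i,\qquad \deg(T_X/T_i)=\sigma_i-(d-2)\delta .
\]
The form $g_2$ is a section of $(T_X/T_1)^\vee\otimes(T_X/T_2)^\vee\otimes\cO(d)$ with $\eps$ zeros. Hence
\begin{equation}\label{sum}
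\sigma_1+\sigma_2+\eps=(3d-4)\delta,\qquad \Delta\cdot C=3\sigma_2+3\eps-(d+2)\delta .
\end{equation}

Suppose $\gamma_1\ne\gamma_2$. Let $\rho_q$ be the order at $q$ of the map $T_1\to T_X/T_2$. Then $\rho=\sum_q\rho_q$ equals $\sigma_1+\sigma_2-d\delta$, so
\begin{equation}\label{rho}
\rho+\eps=(2d-4)\delta .
\end{equation}
Near $q$ we may choose coordinates in which $T_i$ is spanned by $(1,s_i)$, with $s_i$ regular. Then
\begin{equation}\label{factor}
g_2(1,s)=g_{yy}\,(s-s_1)(s-s_2),\qquad \ord_qg_{yy}=\eps_q,\qquad \ord_q(s_1-s_2)=\rho_q .
\end{equation}

We first treat the most delicate situation.

\begin{lemma}\label{unequal}
Suppose that $\pi(C)$ is not a line, that $\gamma_1\ne\gamma_2$, and that $C'=\gamma_2(\hC)$ is a component of $Y$ of strictly smaller multiplicity than $C$. Then $\Delta\cdot C\ge\eps$.
\end{lemma}

\begin{proof}
Lemma~\ref{contact} applies to $C$ and $C'$. Their general orders of contact satisfy $4\le k'<k\le d$.

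\emph{Step 1: $k'\le5$.} Let $\ell_1,\ell_2\in K(C)^6$ be Pl\"ucker vectors of the lines given by $\gamma_1,\gamma_2$, and let $\langle\, ,\rangle$ be the Pl\"ucker pairing. Choose a separating element $t\in K(C)$. Let $q\in\hC$ be a general point, with image $P\in X$, and put $t_0=t(q)$.

Near $P$ the lines $\ell_1(t)$ sweep out a formal surface $\Sigma$, parametrized by $c(t)+u\,b(t)$. Here $c(t)$ is the point of contact and $b(t)$ is the direction of the line. The surface $\Sigma$ is smooth because $\omega|_C\neq0$. We have $f|_\Sigma\in(u^k)$, so $\Sigma$ has an equation congruent to $f$ modulo $\mathfrak m_P^k$. As $k'<k$, the line $\ell_2(t_0)$ meets $\Sigma$ at $P$ with multiplicity exactly $k'$.

The two equations of $\ell_2(t_0)$ restrict to polynomials of degree at most one in $u$ on $\Sigma$. In one of them the coefficient of $u$ is a unit, because $\ell_2(t_0)\neq\ell_1(t_0)$. Eliminating $u$ leaves their determinant, which is $\langle\ell_1(t),\ell_2(t_0)\rangle$ up to a unit. So this function has order exactly $k'$ at $t_0$.

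This holds for general $q$. Writing $\ell_1^{(i)}=d^i\ell_1/dt^i$, we therefore have in $K(C)$
\[
\langle\ell_1^{(i)},\ell_2\rangle=0\quad(0\le i<k'),\qquad \langle\ell_1^{(k')},\ell_2\rangle\ne0 .
\]
If some $\ell_1^{(i)}$ lies in the $K(C)$-span of its predecessors, then all later derivatives lie in that span too. Hence $\ell_1,\ell_1',\dots,\ell_1^{(k')}$ are linearly independent, and $k'+1\le6$.

\emph{Step 2: the zeros of $t_{k'}$ on $C'$.} Fix any $q\in\hC$ and use coordinates as in \eqref{factor}. Pull back $n_j$, $\omega$ and $ds$ by $\gamma_1$, and put $\tau=ds/\omega\in K(C)$. Since $G_2,\dots,G_{k'}$ vanish on $C$, formula \eqref{basic} gives
\[
n_{j+1}=-j\tau n_j\qquad(2\le j<k').
\]
By \eqref{factor}, $\ord_qn_2=\eps_q+\rho_q$. The polynomial $g_3(1,s)$ has regular coefficients and vanishes at $s_1$ and $s_2$. It is therefore divisible by $(s-s_1)(s-s_2)$ in $\cO_{\hC,q}[s]$, and so $\ord_qn_3\ge\rho_q$. It follows that $\ord_q\tau\ge-\eps_q$, and then that
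\[
\ord_qn_{k'}\ge\rho_q-(k'-3)\eps_q .
\]
Since $g_{k'}(1,s_1)=0$, we have
\[
g_{k'}(1,s_2)\equiv k'n_{k'}(s_2-s_1)\pmod{(s_2-s_1)^2}.
\]
So the nonzero section $\gamma_2^*t_{k'}$ has order at least $2\rho_q-(k'-3)\eps_q$ at $q$. Summing over $q$ and using \eqref{rho}, we get
\[
(d-2k')\delta+k'\sigma_2\ \ge\ (4d-8)\delta-(k'-1)\eps .
\]
As $k'\in\{4,5\}$ and $d\ge4$, this yields
\[
6\sigma_2+4\eps\ \ge\ k'\sigma_2+(k'-1)\eps\ \ge\ 3d\delta\ \ge\ 2(d+2)\delta .
\]
By \eqref{sum}, $\Delta\cdot C\ge\eps$.
\end{proof}

\begin{prop}\label{horizontal}
Summing over the horizontal components, we have
\[
\sum_Cr_C\,\Delta\cdot C\ \ge\ \sum_Cr_C\,\eps^*(C).
\]
\end{prop}

\begin{proof}
In Cases 1--4 we prove $\Delta\cdot C\ge\eps^*(C)$. In Case 5 we group the components in pairs.

\emph{Case 1: $C=\tL$.} By \eqref{rho}, $\eps\le2d-4\le8d-14=\Delta\cdot C$.

\emph{Case 2: $\gamma_1=\gamma_2$.} Then $\sigma_1=\sigma_2$, and \eqref{sum} gives $2\,\Delta\cdot C=(7d-16)\delta+3\eps\ge2\eps$.

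\emph{Case 3: $\gamma_2(\hC)\not\subset Y$.} The section $\gamma_2^*t_3$ is nonzero. Locally it is
\[
g_3(1,s_2)=g_3(1,s_2)-g_3(1,s_1),
\]
which is divisible by $s_2-s_1$. Hence $(d-6)\delta+3\sigma_2\ge\rho=(2d-4)\delta-\eps$. By \eqref{sum}, $\Delta\cdot C\ge2\eps$.

\emph{Case 4: $\pi(C)$ is a line $L$ and $C\ne\tL$.} Then $\hC=L$ and $\gamma_2(\hC)=\tL$. So $\delta=1$, $\sigma_2=0$ and
\[
\Delta\cdot C=3\eps-(d+2).
\]
Take coordinates with $L=\{y=z=0\}$, and let $a,b,c$ be the restrictions of $g_{xy},g_{yy},g_{yyy}$ to $L$. With primes denoting $d/dx$, we have along $L$
\[
g_2=2a\xi_1\xi_2+b\xi_2^2,\qquad g_3=3a'\xi_1^2\xi_2+3b'\xi_1\xi_2^2+c\xi_2^3 .
\]
The direction given by $C$ is $(b,-2a)$. The equation $g_3(b,-2a)=0$ reads
\[
(b^2/a)'=\tfrac43c .
\]
A pole of $b^2/a$ would have order at most $d-2$ by \eqref{RH}, so it would give a pole of $c$. Hence $b^2/a$ is regular, and
\begin{equation}\label{half}
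\eps_q=\min(\ord_qa,\ord_qb)\ge\tfrac12\ord_qa .
\end{equation}
By \eqref{RH}, $\eps\ge d-2$.

If $2\eps\ge d+2$, then $\Delta\cdot C\ge\eps$. Otherwise $d\in\{4,5\}$ and $\eps=d-2$. Then equality holds in \eqref{half} for every $q$, so $2\eps_q\le d-2\le3$ and $\eps_q\le1$. Thus $\eps^*(C)=0$, while $\Delta\cdot C=2d-8\ge0$.

\emph{Case 5: all remaining components.} Here $\pi(C)$ is not a line, $\gamma_1\ne\gamma_2$, and $C'=\gamma_2(\hC)$ is a component of $Y$. The numbers $r_C$ and $r_{C'}$ are the multiplicities of $C$ and $C'$ in $Y$.

The covering involution of $S^\circ$ maps $C$ birationally onto $C'$. So $C\mapsto C'$ is an involution on the set of these components. It preserves $\delta$ and $\eps$, and it interchanges $\sigma_1$ and $\sigma_2$. By \eqref{sum},
\[
\Delta\cdot C+\Delta\cdot C'=(7d-16)\delta+3\eps\ge2\eps .
\]
If $C=C'$, this says $\Delta\cdot C\ge\eps$. Otherwise name the pair so that $r_C\ge r_{C'}$. Using Lemma~\ref{unequal} when $r_C>r_{C'}$, we get
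\[
\Delta\cdot(r_CC+r_{C'}C')=(r_C-r_{C'})\,\Delta\cdot C+r_{C'}\,\Delta\cdot(C+C')\ge(r_C+r_{C'})\,\eps .\qedhere
\]
\end{proof}

\section{Vertical components and the proof of Theorem \ref{A}}\label{ver}

Each $V_P$ has $\Delta\cdot V_P=-3$. We show that the horizontal components over $P$ make up for this.

\begin{prop}\label{vertical}
If $\mu_P\ge4$, then
\[
\sum_{C\text{ \rm horizontal}}r_C\sum_{q\in\hC,\ q\mapsto P}\eps_q\ \ge\ 3v_P .
\]
\end{prop}

\begin{proof}
Write $\mu=\mu_P$ and $V=V_P$. Choose coordinates centred at $P$ with tangent plane $z=0$, so that $g$ has order $\mu$. A line $L\subset X$ through $P$ is cut out on $X$, near $P$, by a linear form $\lambda_L(x,y)$. Each $\lambda_L$ divides $g$, so there are at most $\mu$ such lines.

\emph{Step 1: reduction to valuations.} Away from the finitely many planar points, $S\to X$ is finite and flat. There the norm of $t_3$ is, up to a unit, the resultant $\Res(g_2,g_3)$. So this resultant is a local equation of the divisor $\pi_*[Y]$. A local equation of $\pi_*R$ at $P$ is therefore
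\[
\psi=\Res(g_2,g_3)\Big/\prod_{L\ni P}\lambda_L .
\]

The ring $\cO_{S,V}$ is reduced and one-dimensional, with completion $K(s)[[x,y]]/(G_2)$. For a non-zero-divisor $\varphi$ put $\ord_V\varphi=\operatorname{length}\cO_{S,V}/(\varphi)$. Then
\begin{equation}\label{length}
\ord_V\varphi=\sum_wh_w\,w(\varphi).
\end{equation}
Here $w$ runs over the valuations of the curves lying over $V$ in the normalization of $S$, and $h_w$ is the degree of the residue field of $w$ over $K(s)$.

By definition, $v_P=\ord_VG_3$. The number $\ord_V\psi$ is the intersection multiplicity along $V$ of the divisors $S$ and $\pi^*\pi_*R$ in $Y_2$. The pullback of $S$ to the ruled surface $\hC\times_XY_2$ contains the fibre over $q$ with multiplicity $\eps_q$. By the projection formula, $\ord_V\psi$ is thus the left-hand side of the proposition. So it suffices to prove, for each $w$, that
\begin{equation}\label{goal}
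w(\psi)\ge3\,w(G_3).
\end{equation}

\emph{Step 2: orders of differential forms.} Put $e_w=\min(w(x),w(y))\ge1$. Substituting $y=sx$ in $G_2$ gives $\frac{d^2}{dx^2}g(x,sx)$, so $\ord_V(y-sx)=\mu-2$. A general linear form $\lambda(x,y)$ over $K$ has $w(\lambda)=e_w$ for all $w$. It also has $\ord_V\lambda\ge\mu-2$, because $G_2$ has order $\mu-2$. Since $w(y-sx)\ge e_w$, formula \eqref{length} forces
\[
w(y-sx)=e_w\ \text{ for all }w,\qquad \sum_wh_we_w=\mu-2 .
\]
In particular all $h_w$ and $e_w$ are less than $d$, and so are invertible in $K$.

Fix $w$, write $e=e_w$, and let $u$ be a uniformizer. The residue field is separable over $K(s)$, so $du,ds$ is a basis of the differentials of the valuation ring. Extend $w$ to rational $1$-forms and $2$-forms by taking the least value of $w$ on the coefficients in the bases $\{du/u,\ ds\}$ and $\{(du/u)\wedge ds\}$. Then
\[
w(d\varphi)\ge w(\varphi),\qquad w(\eta\wedge\eta')\ge w(\eta)+w(\eta').
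\]
Moreover $w(ds\wedge d\varphi)=w(\varphi)$ whenever $w(\varphi)$ is invertible in $K$. Since $ds\wedge\omega=ds\wedge d(y-sx)$, we obtain
\begin{equation}\label{orders}
w(dx)\ge e,\qquad w(\omega)\ge e,\qquad w(ds\wedge\omega)=e .
\end{equation}

\emph{Step 3: two identities.} On $S$ we have
\[
G_3\,dx+n_3\,\omega+2n_2\,ds=0,\qquad dn_2=n_3\,dx+(\partial_yn_2)\,\omega+g_{yy}\,ds .
\]
Wedging the first equation with $\omega$ gives
\begin{equation}\label{id1}
G_3\,dx\wedge dy=-2n_2\,ds\wedge\omega .
\end{equation}
Wedging it with $dx$ gives $n_3\,dx\wedge\omega=-2n_2\,dx\wedge ds$. Wedging the second equation with $\omega$ then gives
\begin{equation}\label{id2}
g_{yy}\,ds\wedge\omega=dn_2\wedge\omega+2n_2\,dx\wedge ds .
\end{equation}
Put $T=w(G_3)$ and $\Lambda=w(dx\wedge dy)-e$. By \eqref{orders}, \eqref{id1} and \eqref{id2},
\begin{equation}\label{values}
w(n_2)=T+\Lambda,\qquad w(g_{yy})\ge T+\Lambda .
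\end{equation}

\emph{Step 4: the resultant and the lines.} Put $\xi=(1,s)$ and $\eta=(0,1)$. On $S$ we have $g_2(\alpha\xi+\beta\eta)=\beta(2n_2\alpha+g_{yy}\beta)$. Hence
\[
\Res(g_2,g_3)=\pm\,G_3\cdot g_3(g_{yy}\xi-2n_2\eta).
\]
The cubic form $g_3$ has regular coefficients, so \eqref{values} gives
\begin{equation}\label{res}
w(\Res(g_2,g_3))\ge4T+3\Lambda .
\end{equation}

Let $\lambda(x,y)$ be any nonzero linear form over $K$, and let $\lambda^*$ be an independent one. Then
\[
\Lambda+e=w(d\lambda\wedge d\lambda^*)\ge w(\lambda)+e ,
\]
so $e\le w(\lambda)\le\Lambda$. Up to scalars, at most one $\lambda$ has $w(\lambda)>e$. Also $T\ge(\mu-3)e$, because the third derivatives of $g$ have order at least $\mu-3$. There are at most $\mu$ lines through $P$, so
\[
w\Big(\prod_{L\ni P}\lambda_L\Big)\le\Lambda+(\mu-1)e\le\Lambda+T+2e\le T+3\Lambda .
\]
Subtracting this from \eqref{res} proves \eqref{goal}.
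\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Propositions~\ref{horizontal} and \ref{vertical} give
\[
\Delta\cdot R=\sum_Cr_C\,\Delta\cdot C-3\sum_Pv_P\ \ge\ \sum_Cr_C\,\eps^*(C)-3\sum_Pv_P\ \ge\ 0,
\]
which is \eqref{key}. By \eqref{degrees} this means
\[
(8d-14)\big(d(11d-24)-N\big)\ \ge\ 6d(d-3)(3d-2).
\]
Solving for $N$ gives the stated bound. The final strict inequality in the theorem is equivalent to $7d>22$.
\end{proof}

\section{Proof of Theorem \ref{B}}

\subsection{The bound}
By \eqref{degrees},
\[
M_4\cdot Y=5d(d-4)(7d-12).
\]
This is the classical number of five-point tangents of a general surface (see \cite[Ch.~11]{EH}). We show that each line on $X$ accounts for at least $5(d-4)$ of it.

Let $L=\{x_2=x_3=0\}\subset X$, and write
\[
f\equiv x_2A(x_0,x_1)+x_3B(x_0,x_1)\pmod{(x_2,x_3)^2}.
\]
As $X$ is smooth, $A$ and $B$ are coprime forms of degree $d-1$. So $x_0A,x_1A,x_0B,x_1B$ are linearly independent. Their Wronskian is nonzero, since $p=0$ or $p>d$, and it has $4(d-3)$ zeros counted with multiplicity.

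The curve $\tL$ is a fibre of $\Phi$ over the Grassmannian. Its normal bundle is trivial, with fibre the space of pairs $(\lambda_1,\lambda_2)$ of linear forms on $L$. The derivative along $\tL$ of the section defining $Y\subset\Phi$ sends $(\lambda_1,\lambda_2)$ to the $3$-jet of $\lambda_1A+\lambda_2B$. Its determinant is therefore the Wronskian. In particular $Y$ is reduced at the generic point of $\tL$.

Let $D$ be the union of the pairwise disjoint curves $\tL$. Let $\cR\subset Y$ be defined by the ideal $(I_Y:I_D)$. The curve $Y$ is a local complete intersection, so $\cR$ has no embedded points and its cycle is $R$. No $\tL$ is a component of $\cR$.

At a point of $\tL$, write $I_{\tL}=(u_1,\dots,u_4)$ and $I_Y=(a_1,\dots,a_4)$, with $a_i=\sum_j c_{ij}u_j$. Both are regular sequences, so the standard linkage formula (see \cite[\S2.3]{BH}) gives
\[
(I_Y:I_{\tL})=I_Y+(\det(c_{ij})).
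\]
On $\tL$ this determinant is the Wronskian up to a unit. Hence the scheme $\cR\cap\tL$ has length $4(d-3)$.

The section $t_4$ vanishes on $D$. By hypothesis it vanishes identically on no component of $\cR$. So its zero scheme on $\cR$ has length $M_4\cdot R$ and contains $\cR\cap D$. Since $M_4\cdot\tL=d-8$, we get
\[
5d(d-4)(7d-12)-(d-8)N=M_4\cdot R\ \ge\ 4(d-3)N .
\]
Thus $5(d-4)N\le5d(d-4)(7d-12)$, and the bound follows because $d\ge5$.

\subsection{The Maschke octic}
Let $X$ be the smooth complex surface
\[
\sum_ix_i^8+14\sum_{i<j}x_i^4x_j^4+168\,x_0^2x_1^2x_2^2x_3^2=0 .
\]
We use the following known facts. The equation is invariant under the product of two binary octahedral groups acting on $\CC^4\cong\CC^2\otimes\CC^2$, and $X$ contains $352=8\,(7\cdot8-12)$ lines \cite[\S3]{BS}. Under the reflection group $G_{31}$, which preserves $X$, the lines form two orbits, of sizes $160$ and $192$ \cite[\S6.5]{BoS}. It remains to check the hypothesis of Theorem~\ref{B}.

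An element of order $3$ in the second binary octahedral group acts, in suitable new coordinates, as $\operatorname{diag}(\zeta,\zeta,\zeta^2,\zeta^2)$ with $\zeta=e^{2\pi i/3}$. Invariance forces
\[
f\equiv x_2A(x_0,x_1)+x_3B(x_0,x_1)\pmod{(x_2,x_3)^4}.
\]
So $L=\{x_2=x_3=0\}$ lies on $X$, and the line joining $(x_0:x_1:0:0)$ to $(0:0:B:-A)$ has contact at least $4$ with $X$. Thus $Y$ has a second horizontal component over $L$. The same holds over each of the at least $160$ lines in the $G_{31}$-orbit of $L$.

Now $H\cdot Y=512=352+160$. Hence the horizontal part of $R$ consists of exactly $160$ such components, each of multiplicity one in $Y$. By Lemma~\ref{contact}, their general order of contact is exactly $4$.

Suppose that $\mu_P\ge5$ for some $P$. By Proposition~\ref{vertical}, $P$ lies on one of these $160$ lines, and we may assume $P\in L$. The first binary octahedral group acts on $L$ through the octahedral group, whose orbits have at least $6$ points. At each point of the orbit of $P$, the function $a$ of \eqref{RH} has order at least $\mu_P-2\ge3$. This contradicts $\sum_q\ord_qa=12$.

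So $t_4$ vanishes identically on no component of $R$, and only finitely many lines have five-point contact with $X$. This completes the proof of Theorem~\ref{B}. \qed

\end{document}
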